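\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{rmq}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\wtX}{\widetilde{X}_n}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hC}{\widehat{C}}

\title[Arbitrary rank perturbations of large random matrices]{The eigenvalues of arbitrary rank perturbations of large random matrices}
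\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenvalues of $X+P$ and $X(I+P)$, where $X$ and $P$ are independent $n\times n$ Hermitian matrices, one of which is orthogonally or unitarily invariant. Nothing is assumed about the rank of $P$ or the shape of either spectrum.

We prove that each eigenvalue of $X+P$ lies within $O(\min(\|X\|,\|P\|)/\sqrt n)$ of the corresponding quantile of the free convolution of the two empirical spectral measures, with subgaussian tails. We also prove that the spectral measure of $X+P$ is within $O(\log n/n)$ of this convolution in Kolmogorov distance. The constants are universal and both rates are optimal. The BBP phase transition for perturbations of rank $o(n)$ is a consequence. The same rates hold for the multiplicative model and for every self-adjoint polynomial in Haar and deterministic matrices.
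\end{abstract}

\maketitle

\section{Introduction}

Let $X_n$ and $P_n$ be $n\times n$ symmetric (or Hermitian) matrices, one of which has been conjugated by a Haar-distributed matrix. This paper is about the following question.
\begin{quote}
Given the spectra of $X_n$ and $P_n$, where is the $k$-th eigenvalue of $X_n+P_n$, and how precisely can it be predicted?
\end{quote}
Benaych-Georges and Nadakuditi \cite{BGN} answered it asymptotically for the extreme eigenvalues. They assumed that $P_n$ has a fixed number of fixed non-zero eigenvalues, that the spectral measure of $X_n$ has a limit $\mu_X$, and that $X_n$ has no outliers. An eigenvalue $\theta>0$ of $P_n$ then creates an outlier at $G_{\mu_X}^{-1}(1/\theta)$ if it exceeds a threshold, and none otherwise. This is the general form of the phase transition of Baik, Ben Arous and P\'ech\'e \cite{BBP}. It was noted in \cite{BGN} that the transforms in these formulas are the ones that linearize free convolution.

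We show that free convolution answers the question in all cases, provided that it is applied to the \emph{empirical} measures $\mu_{X_n}$ and $\mu_{P_n}$. The $k$-th eigenvalue is within $O(n^{-1/2})$ of the $k$-th quantile of $\mu_{X_n}\boxplus\mu_{P_n}$. With high probability, it also lies between the quantiles of index $k\pm O(\log n)$. These two statements cover outliers, critical spikes, edges, cusps, atoms and the bulk without distinguishing between them.

Earlier work falls into three groups. The first extends \cite{BGN} directly. Huang \cite{Huang} allows rank $r=o(n)$ and locates the outliers that stay at a fixed distance from the bulk, with error $O(\sqrt{r/n})$. Belinschi, Bercovici, Capitaine and F\'evrier \cite{BBCF} find the limits of the outliers when both matrices have full rank, convergent spectral measures and finitely many spikes.

The second group concerns strong convergence \cite{HT,CM}. For polynomials in Haar unitary and deterministic matrices, Parraud \cite{Par} showed that every eigenvalue is eventually within $n^{-\alpha}$ of the spectrum of the free model, for each $\alpha<1/2$. This bound is one-sided and does not say which eigenvalue goes where. Without deterministic matrices, Chen, Garza-Vargas and van Handel \cite{CGV} bound the norm from above with error $\sqrt{\log n/n}$. Collins and Yamagishi \cite{CY} bound it from above with error $n^{-1/2}$ for linear GUE pencils with positive coefficients. Bandeira, Cipolloni, Schr\"oder and van Handel \cite{BCSH} prove two-sided Hausdorff bounds for Gaussian matrices, of order $n^{-1/4}(\log n)^{3/4}$ for the pencils considered here. They also explain how an outlier appears in the free model as a component of mass $1/n$.

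The third group concerns rigidity. Bao, Erd\H{o}s and Schnelli \cite{BES} obtain the Kolmogorov rate $n^{-1+\eps}$ for $X_n+P_n$ when both spectra are close to densities that are supported on one interval and have suitable power laws at the edges. Local laws for polynomials in Wigner matrices hold under conditions on the associated Dyson equation \cite{EKN}. The rate $\log n/n$ is known for particular ensembles, among them the GUE, Wigner matrices and the Jacobi unitary ensemble \cite{CFLW,BLZ,DL}. As far as we know, neither of our two bounds was available for general spectra.

Our proofs follow the log-determinant of a free model while its semicircular part is gradually replaced by a matrix Brownian motion. Interpolation between random matrices and free operators is the method of \cite{CGP,BBH}, see also \cite{WLZ}. Stochastic flows of this kind were used for rigidity in \cite{HL,SW}. The use of the imaginary part of the Dyson equation to control its linearization is familiar from \cite{AEK}. We also use linearization of polynomials \cite{HT,And}, a reduction of Haar matrices to Gaussian ones in the spirit of \cite{CM}, and Cayley transforms of Gaussian matrices, which appear in \cite{BC}. The main new ingredient is Proposition \ref{estimates}, which bounds the It\^o correction with no stability or regularity assumption.

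Section \ref{sec:main} contains the statements and Section \ref{sec:ex} shows that they are sharp. Section \ref{sec:outline} sketches the argument. The master equations are derived in Section \ref{sec:master} and applied in Sections \ref{sec:a}--\ref{sec:cor}. Four elementary lemmas are proved in the Appendix.

\section{Main results}\label{sec:main}

\subsection{Definitions and hypotheses}
Let $n\ge2$. Let $X_n$ and $P_n$ be independent $n\times n$ real symmetric (or Hermitian) random matrices. We assume that the law of at least one of them is invariant under orthogonal (or unitary) conjugation. The other may be deterministic.

\subsection{Notation}
For a Hermitian $d\times d$ matrix $H$, we write $\la_1(H)\ge\cdots\ge\la_d(H)$ for its eigenvalues and $\mu_H$ for their empirical distribution. We put $N_H(x)=\#\{k:\la_k(H)>x\}$. When $H$ is compared with a compactly supported probability measure $\nu$, we put
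\[
N_\nu(x)=d\cdot\nu((x,\infty)),\qquad \gamma(\alpha)=\inf\{x:N_\nu(x)\le\alpha\}\quad(0<\alpha<d),
\]
with $\gamma(\alpha)=+\infty$ for $\alpha\le0$ and $\gamma(\alpha)=-\infty$ for $\alpha\ge d$. The two errors that we estimate are
\[
\Delta_k(H,\nu)=\sup_{k-1<\alpha<k}|\la_k(H)-\gamma(\alpha)|,\qquad
\cK(H,\nu)=\sup_{x\in\R}|N_H(x)-N_\nu(x)|.
\]
Thus $\max_k\Delta_k$ is the $\infty$-Wasserstein distance between $\mu_H$ and $\nu$, and $\cK/d$ is their Kolmogorov distance.

We write $\|\cdot\|$ for the operator norm, $\Tr$ for the trace, $\|M\|_2^2=\Tr M^*M$, and $\tr=\frac1n\Tr$ on $M_n=M_n(\mathbb C)$. Free variables belong to a finite von Neumann algebra $(\mathcal A,\tau)$ that contains $(M_n,\tr)$.

\subsection{Eigenvalues under additive perturbations}
Let
\[
\wtX=X_n+P_n,\qquad \nu_n=\mu_{X_n}\boxplus\mu_{P_n},\qquad \delta_n=\min(\|X_n\|,\|P_n\|)/\sqrt n.
\]

\begin{Th}[Location of every eigenvalue]\label{location}
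There is a universal constant $C$ such that, for all $1\le k\le n$ and $u\ge0$,
\[
\Pro\big\{\Delta_k(\wtX,\nu_n)>C(1+u)\,\delta_n\big\}\le2e^{-u^2}.
\]
\end{Th}

In particular, $\la_1(\wtX)$ is within $O(\delta_n)$ of the right end of the support of $\nu_n$. By a union bound, $\max_k\Delta_k=O(\delta_n\sqrt{\log n})$ with high probability.

\begin{Th}[Rigidity]\label{rigidity}
There is a universal constant $C$ such that, for all $u\ge0$,
\[
\Pro\big\{\cK(\wtX,\nu_n)>C(\log n+u\sqrt{\log n})\big\}\le e^{-u^2}.
\]
\end{Th}

On the event $\cK\le M$ we have $\gamma(k+M)\le\la_k(\wtX)\le\gamma(k-1-M)$ for all $k$.

The following corollary contains \cite[Theorem 2.1]{BGN}. The smallest eigenvalues are obtained by changing signs.

\begin{cor}[Eigenvalue phase transition]\label{bbp}
Suppose that, almost surely, $\mu_{X_n}$ converges weakly to a compactly supported measure $\mu_X$, the extreme eigenvalues of $X_n$ converge to the ends $a\le b$ of its support, and $P_n$ has rank $o(n)$. Let $\theta_1\ge\theta_2\ge\cdots$ be the eigenvalues of $P_n$, which may depend on $n$ and need not be bounded. With $G_{\mu_X}(x)=\int(x-y)^{-1}\ud\mu_X(y)$, set
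\[
\rho_i=\begin{cases}G_{\mu_X}^{-1}(1/\theta_i)&\text{if }\theta_i>1/G_{\mu_X}(b^+),\\ b&\text{otherwise.}\end{cases}
\]
Then $\max_{i\le k_n}|\la_i(\wtX)-\rho_i|\to0$ almost surely, for any sequence $k_n=o(n)$.
\end{cor}

\subsection{Eigenvalues under multiplicative perturbations}
Assume now that $X_n\ge0$. The matrix $X_n(I_n+P_n)$ has the same eigenvalues as $X_n^{1/2}(I_n+P_n)X_n^{1/2}$.

\begin{Th}[Location and rigidity]\label{mult}
Theorems \ref{location} and \ref{rigidity} hold with
\[
\wtX=X_n^{1/2}(I_n+P_n)X_n^{1/2},\qquad\nu_n=\mu_{X_n}\boxtimes\mu_{I_n+P_n},\qquad\delta_n=\|X_n\|\,\|P_n\|/\sqrt n.
\]
\end{Th}

\subsection{Extensions}
The three theorems above are special cases of the next one. Let $Q$ be a self-adjoint noncommutative $*$-polynomial. Let $U=(U_j)$ be independent Haar matrices on $O(n)$ (or on $U(n)$), and let $w=(w_j)$ be free Haar unitaries, free from $M_n$. Let $A=A^*$ and $B=(B_i)$ be deterministic elements of $M_n$.

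\begin{Th}[Polynomials in Haar matrices]\label{haar}
Let $H=A+Q(U,B)$ and let $\nu$ be the distribution of $h=A+Q(w,B)$. There is a constant $C_Q$, depending only on $Q$, such that for all $u\ge0$:

\noindent\textup{(a)} if $\|B_i\|\le1$ for all $i$, then $\Pro\{\Delta_k(H,\nu)>C_Q(1+u)/\sqrt n\}\le2e^{-u^2}$ for every $k$;

\noindent\textup{(b)} for arbitrary $B_i$, $\Pro\{\cK(H,\nu)>C_Q(\log n+u\sqrt{\log n})\}\le e^{-u^2}$.
\end{Th}

This is in turn deduced from a Gaussian statement. Let $\Xi_j$ be finitely many independent centered Gaussian Hermitian $n\times n$ matrices with
\begin{equation}\label{cov}
\E[(\Xi_j)_{ab}(\Xi_j)_{cd}]=\tfrac1n(\delta_{ad}\delta_{bc}+\epsilon_j\delta_{ac}\delta_{bd}),\qquad\epsilon_j\in\{0,1,-1\}.
\end{equation}
The three values of $\epsilon_j$ give the GUE, the GOE, and $i$ times a real antisymmetric matrix. Let $\xi_j$ be free standard semicircular variables, free from $M_n$. Given Hermitian $C_j\in M_m$, set
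\[
K=\sum_jC_j\otimes\Xi_j,\qquad\mathsf k=\sum_jC_j\otimes\xi_j,\qquad\sigma^2=\Big\|\sum_jC_j^2\Big\|.
\]

\begin{Th}[Gaussian pencils]\label{gauss}
Let $Y\in M_m\otimes M_n$ be Hermitian, let $H=Y+K$, and let $\nu$ be the distribution of $h=Y+\mathsf k$. For all $u\ge0$:

\noindent\textup{(a)} $\Pro\{\Delta_k(H,\nu)>Cm^3\sigma(1+u)/\sqrt n\}\le2e^{-u^2}$ for every $k$, with $C$ universal;

\noindent\textup{(b)} $\Pro\{\cK(H,\nu)>C_m(\log n+u\sqrt{\log n})\}\le e^{-u^2}$, with $C_m$ depending only on $m$.
\end{Th}

\begin{rmq}[What is not covered]
Our rates are optimal uniformly over spectra, but not for each spectrum. At a square-root edge, our upper bound on the first $O(\log n)$ eigenvalues has error $n^{-1/2}$, whereas \cite{BES} gives $n^{-2/3+\eps}$ under its hypotheses. When $m$ grows quickly with $n$, the bounds of \cite{BCSH,CGV} are better than Theorem \ref{gauss}. We do not treat eigenvectors.
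\end{rmq}

\section{Examples}\label{sec:ex}
In both examples, $P_n=UX_nU^*$ with $X_n$ deterministic and $U$ Haar-distributed.

\subsection{Resonant spikes: sharpness of Theorem \ref{location}}
If $X_n=\diag(1,0,\dots,0)$, then $\la_1(\wtX)=1+|U_{11}|$. This fluctuates on the scale $n^{-1/2}$, so no deterministic prediction is more accurate.

The factor $\sqrt{\log n}$ in the bound on $\max_k\Delta_k$ is also necessary. Let $r=\lfloor n^{1/10}\rfloor$, $\theta_i=2-i/r$, $\Theta=\diag(\theta_1,\dots,\theta_r)$ and $X_n=\Theta\oplus0$. If $U_r$ is the upper left $r\times r$ corner of $U$, the first $2r$ eigenvalues of $\wtX$ are those of
\[
\begin{pmatrix}\Theta&\Theta^{1/2}U_r\Theta^{1/2}\\ \Theta^{1/2}U_r^*\Theta^{1/2}&\Theta\end{pmatrix}.
\]
The diagonal part has double eigenvalues with gaps $1/r$, and $\|U_r\|=O(r/\sqrt n)$ in probability. Perturbation theory gives $\la_{2i-1}(\wtX)=\theta_i(1+|U_{ii}|)+O(r^3/n)$ in probability, uniformly in $i$. For $r=o(\sqrt n)$, the matrix $\sqrt nU_r$ is asymptotically standard Gaussian in total variation \cite{J1,J2}. Hence, for any deterministic numbers $c_i$, we have $\max_i|\la_{2i-1}(\wtX)-c_i|\ge c\sqrt{\log n/n}$ with probability tending to one, where $c>0$ is a constant.

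\subsection{Two projections: sharpness of Theorem \ref{rigidity}}
Let $X_n$ be a projection of rank $n/2$ and let $U$ be unitary. Then $\nu_n$ is the arcsine law on $[0,2]$. The eigenvalues of $\wtX$ are $1\pm\sqrt{y_i}$, where the $n/2$ points $y_i$ form a Jacobi unitary ensemble with constant weight on $[0,1]$ \cite{Col}. So $\cK(\wtX,\nu_n)$ is the largest deviation of the counting function of the $y_i$ from its arcsine approximation. By \cite{DL}, this is of order $\log n$ with probability tending to one.

\section{Outline of the proofs}\label{sec:outline}
Let $K_t$ be a Brownian motion with $K_1=K$. The operator $Y+K_t+\sqrt{1-t}\,\mathsf k$ equals $h$ at time $0$ and $H$ at time $1$. We follow its log-determinant $L_t(z)$, whose imaginary part is a smoothed counting function. The leading terms in It\^o's formula cancel and two drift terms remain.

\subsection{Location}
The first drift term moves the counting function sideways, by at most $O(n^{-1/2})$ in total. The second has total size $O(1/(\sqrt n\,\im z))$, \emph{however many eigenvalues lie near $z$}. Therefore $\E N_H$ and $N_\nu$ agree up to $1/8$ after a shift of order $n^{-1/2}$. Since $N_H$ is an integer and the eigenvalues are concentrated, this locates each of them.

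\subsection{Rigidity}
Here we use a matrix-valued spectral parameter. It is chosen so that the free model has about $\log n$ eigenvalues nearby in each of the $m$ directions. As long as this persists, the drift and the quadratic variation grow at rate $O(1/(1-t))$. The singularity is cut off at $1-t=n^{-2}$, which produces the factor $\log n$.

\subsection{From Gaussian to Haar matrices}
Multiplying a Haar matrix on both sides by Cayley transforms of Gaussian matrices does not change its law. With a suitable scaling, the free versions of these transforms have trace zero. They then turn \emph{any} fixed unitary matrix into a free Haar unitary.

\section{The exact master equations for the log-determinant}\label{sec:master}

\subsection{The Dyson equation}
We identify $R\in M_m$ with $R\otimes I_n$ and put $\cS(R)=\sum_jC_jRC_j$. The form $\Tr(\Pi\,\cS(\Pi'))$ is symmetric, and it is increasing in $\Pi,\Pi'\ge0$. For $F\in M_m\otimes M_n$, let $\lan F\ran=(\mathrm{id}\otimes\tr)(F)\in M_m$, and let $F^{\mathsf t}$ be the transpose of $F$ in the second factor. We extend $\Tr$ to $M_m\otimes\mathcal A$ as $\Tr\otimes n\tau$. Let $\mathcal E$ be the conditional expectation onto $M_m\otimes M_n$.

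For $0\le s\le1$ and $Z\in M_m$ with $J:=\im Z>0$, define
\[
L(s,Y,Z)=\Tr\log(Z-Y-\sqrt s\,\mathsf k),\qquad G=\mathcal E\big[(Z-Y-\sqrt s\,\mathsf k)^{-1}\big],\qquad g=\lan G\ran.
\]
The operator inside the logarithm has its spectrum in the upper half-plane, and we use the principal branch. The function $L$ is holomorphic in $Z$, smooth in $(s,Y)$ for $s>0$, and continuous up to $s=0$.

We use one standard fact, for which see \cite{NSS} and \cite[Chapters 9 and 10]{MS}. The element $\mathsf k$ is semicircular over $M_m\otimes M_n$ with covariance $F\mapsto\cS(\lan F\ran)$, and consequently
\begin{equation}\label{dyson}
G=(\Omega-Y)^{-1},\qquad\Omega:=Z-s\,\cS(g).
\end{equation}
Put $W=\im\Omega$ and $\Gamma=-\im g>0$. Taking imaginary parts in \eqref{dyson} gives
\begin{equation}\label{ward}
W=J+s\,\cS(\Gamma),\qquad-\im G=GWG^*=G^*WG.
\end{equation}
Set $\hG=W^{1/2}GW^{1/2}$ and $\hC_j=W^{-1/2}C_jW^{-1/2}$. Since $\hG^{-1}-i$ is Hermitian, $\|\hG\|\le1$. Hence $\Gamma\le W^{-1}\le J^{-1}$. By \eqref{ward},
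\begin{equation}\label{chi}
\chi:=\frac1n\sum_j\|\hG\hC_j\|_2^2=\Tr\big(W^{-1}\cS(\Gamma)\big)\le\min\Big\{\frac ms,\ \Tr\big(J^{-1}\cS(J^{-1})\big)\Big\}.
\end{equation}

\subsection{The evolution equation}
Let $(K_t)_{0\le t\le1}$ be a Brownian motion such that $K_1$ has the law of $K$. Put $L_t(Z)=L(1-t,Y+K_t,Z)$. Below, $G$, $\Omega$, $\Gamma$ and $\chi$ are evaluated at the same point, with $s=1-t$. The symbol $\E_K$ denotes expectation over an independent copy of $K$. We put $v=\lan GKG\ran$, and $\dot\Omega$ denotes the derivative of $\Omega$ with respect to $Y$ in the direction $K$.

\begin{propo}\label{ito}
We have $\ud L_t(Z)=-\Tr(G\,\ud K_t)+(D_1+D_2)\,\ud t$, where
\[
D_1=-\frac1{2n}\sum_j\epsilon_j\Tr(GC_jG^{\mathsf t}C_j),\qquad D_2=\frac n2\,\E_K\Tr(\dot\Omega v).
\]
Both terms are holomorphic in $Z$. Moreover,
\begin{equation}\label{dot}
\dot\Omega=T(\dot\Omega)-s\,\cS(v),\qquad\text{where }T(R)=s\,\cS(\lan GRG\ran).
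\end{equation}
\end{propo}

\begin{proof}
The derivative of $L$ in the direction $K$ is $-\Tr(GK)$. By \eqref{dyson}, the derivative of $G$ is $G(K-\dot\Omega)G$. This gives \eqref{dot} and
\[
\partial_K^2L=-\Tr(GKGK)+n\Tr(\dot\Omega v).
\]
By \eqref{cov}, $\E[\Xi_jM\Xi_j]=\tr(M)I_n+\epsilon_jM^{T}/n$ for $M\in M_n$. Hence $\E_K\Tr(GKGK)=n\Tr(g\cS(g))-2D_1$. Finally,
\[
\partial_sL=-\frac1{2s}\big(\Tr((Z-Y)G)-mn\big)=-\frac1{2s}\Tr((Z-\Omega)G)=-\frac n2\Tr(g\cS(g)).
\]
The drift in It\^o's formula is $-\partial_sL+\frac12\E_K\partial_K^2L=D_1+D_2$. For fixed $Z$ all these derivatives are bounded, so the formula holds up to $t=1$.
\end{proof}

\subsection{Bounds on the drift}

\begin{propo}\label{estimates}
For $0<s\le1$ the following hold.
\begin{itemize}
\item[(i)] $\E_K|\Tr(GK)|^2\le2m\chi$ and $|D_1|\le\chi/2$.
\item[(ii)] $|\im D_1|\le m\sigma(ns)^{-1/2}\cdot n\Tr\Gamma$.
\item[(iii)] If $Z=z$ is a scalar, then $|D_2|\le m^3\sigma(ns)^{-1/2}/\im z$.
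\item[(iv)] If $n\Gamma\ge J^{-1}$, then $|D_2|\le m^4\chi$.
\end{itemize}
\end{propo}

\begin{proof}
\emph{A variance bound.} By \eqref{cov}, $\E|\Tr(M\Xi_j)|^2\le\frac2n\|M\|_2^2$. Write $F,F'\in M_m\otimes M_n$ as arrays of $n\times n$ blocks. The $(p,q)$ entry of $\lan FKF'\ran$ is $\sum_j\tr\big(\Xi_j\sum_lF'_{lq}(FC_j)_{pl}\big)$. The Cauchy--Schwarz inequality in $l$ gives
\begin{equation}\label{var}
\E_K\|\lan FKF'\ran\|_2^2\le\frac2{n^3}\Big(\sum_{l,q}\|F'_{lq}\|^2\Big)\sum_j\|FC_j\|_2^2.
\end{equation}
Let $\widehat K=\sum_j\hC_j\otimes\Xi_j$ and $\hat v=W^{1/2}vW^{1/2}=\lan\hG\widehat K\hG\ran$. Since $\|\hG\|\le1$, the bound \eqref{var} with the $\hC_j$ in place of the $C_j$ gives
\begin{equation}\label{vhat}
\E_K\|\hat v\|_2^2\le2m^2\chi/n^2.
\end{equation}

\emph{Proof of (i).} We have $\Tr(GK)=\sum_j\Tr\big(\Xi_j\sum_p(\hG\hC_j)_{pp}\big)$. Its second moment is at most $\frac{2m}n\sum_j\|\hG\hC_j\|_2^2=2m\chi$. Next, $\Tr(GC_jG^{\mathsf t}C_j)=\Tr(\hG\hC_j(\hG\hC_j)^{\mathsf t})$, and partial transposition preserves $\|\cdot\|_2$. So $|D_1|\le\chi/2$.

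\emph{Proof of (ii).} The bilinear form $b(F,F')=\sum_j\epsilon_j\Tr(FC_jF'^{\mathsf t}C_j)$ is symmetric, and it is real on Hermitian matrices. With $\Phi=-\im G\ge0$, it follows that $\im b(G,G)=-2\re b(\Phi,G)$. Now $b(\Phi,G)=\Tr(\Phi'F^{\mathsf t})$, where
\[
\Phi'=\Gamma^{-1/2}\Phi\Gamma^{-1/2},\qquad F=\sum_j\epsilon_j\Gamma^{1/2}C_jGC_j\Gamma^{1/2}.
\]
As $\Phi'\ge0$ and $\lan\Phi'\ran=I_m$, we have $\|\Phi'\|_2\le\Tr\Phi'=mn$. The row $(\Gamma^{1/2}C_j)_j$ has norm at most $\sigma\|\Gamma\|^{1/2}$. Using $s\cS(\Gamma)\le W$, we get
\[
\|F\|_2^2\le\sigma^2\|\Gamma\|\Tr(G\cS(\Gamma)G^*)\le\frac{\sigma^2\|\Gamma\|}s\Tr(GWG^*)\le\frac{n\sigma^2}s(\Tr\Gamma)^2.
\]
Thus $|\im D_1|\le|b(\Phi,G)|/n\le m\sigma\sqrt{n/s}\,\Tr\Gamma$.

\emph{Solving \eqref{dot}.} For $R\in M_m$ and $\Pi,\Pi'\ge0$, write $R\prec(\Pi,\Pi')$ if
\[
|x^*Ry|^2\le(x^*\Pi x)(y^*\Pi'y)\qquad\text{for all }x,y\in\mathbb C^m.
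\]
For invertible $\Pi,\Pi'$, the relation $R\prec c\,(\Pi,\Pi')$ means $\|\Pi^{-1/2}R\Pi'^{-1/2}\|\le c$. By Cauchy--Schwarz, such relations can be added. They also imply $ARB\prec(A\Pi A^*,B^*\Pi'B)$ for $A,B\in M_m$. Hence $R\prec(\Pi,\Pi')$ implies $\cS(R)\prec(\cS(\Pi),\cS(\Pi'))$ and $T(R)\prec(T_+\Pi,T_-\Pi')$, where
\[
T_+\Pi=s\,\cS(\lan G\Pi G^*\ran),\qquad T_-\Pi=s\,\cS(\lan G^*\Pi G\ran).
\]
By \eqref{ward}, $W=J+T_\pm W$. Since the maps $T_\pm$ preserve positivity, $\sum_{l\ge0}T_\pm^lJ\le W$ and $T_\pm^lW\to0$. So $T^l\to0$, and \eqref{dot} gives $\dot\Omega=-\sum_{l\ge0}T^l(s\cS(v))$. We conclude that
\begin{equation}\label{solve}
s\cS(v)\prec c\,(J,J)\quad\text{or}\quad s\cS(v)\prec c\,(T_+J,T_-J)\qquad\Longrightarrow\qquad\dot\Omega\prec c\,(W,W).
\end{equation}
In that case,
\begin{equation}\label{pair}
|\Tr(\dot\Omega v)|=|\Tr(W^{-1/2}\dot\Omega W^{-1/2}\hat v)|\le c\sqrt m\,\|\hat v\|_2.
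\end{equation}

\emph{Proof of (iii).} Let $\eta=\im z$, $\Pi=\lan GG^*\ran$, $\Pi'=\lan G^*G\ran$ and $c_0=\|\Pi^{-1/2}v\Pi'^{-1/2}\|$. Then $s\cS(v)\prec(c_0/\eta)(T_+J,T_-J)$, so \eqref{pair} holds with $c=c_0/\eta$. The matrices $F=\Pi^{-1/2}G$ and $F'=G\Pi'^{-1/2}$ satisfy $\|F\|_2^2=\|F'\|_2^2=mn$. Hence \eqref{var} gives $\E_Kc_0^2\le2m^2\sigma^2/n$. By \eqref{vhat} and $\chi\le m/s$,
\[
|D_2|\le\frac{n\sqrt m}{2\eta}\Big(\frac{2m^2\sigma^2}n\Big)^{1/2}\Big(\frac{2m^3}{n^2s}\Big)^{1/2}=\frac{m^3\sigma}{\eta\sqrt{ns}}.
\]

\emph{Proof of (iv).} We have $v\prec\|\hat v\|(W^{-1},W^{-1})$. Also,
\[
\Tr\big(J^{-1}s\cS(W^{-1})\big)\le ns\Tr\big(\Gamma\cS(W^{-1})\big)=ns\chi\le mn,
\]
so that $s\cS(W^{-1})\le mnJ$. Hence \eqref{solve} applies with $c=mn\|\hat v\|$. By \eqref{pair} and \eqref{vhat},
\[
|D_2|\le\tfrac12n^2m^{3/2}\,\E_K\|\hat v\|_2^2\le m^4\chi.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{gauss}(a)}\label{sec:a}
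We may assume that $\sigma>0$.

\begin{propo}\label{count}
Let $\Delta=82\,m^3\sigma/\sqrt n$. For all $x\in\R$,
\begin{equation}\label{sandwich}
N_\nu(x+\Delta)-\tfrac18\le\E N_H(x)\le N_\nu(x-\Delta)+\tfrac18.
\end{equation}
\end{propo}

\begin{proof}
Put $\delta=\sigma/\sqrt n$, $\ell=40m^3\delta$ and $\varphi(x)=\ell^{-1}(1-|x|/\ell)_+$. For $\eta>0$ define
\[
f(t,x)=\frac1\pi\int\varphi(y-x)\,\E\im L_t(y+i\eta)\,\ud y.
\]
Note that $\partial_y\im L_t(y+i\eta)=-n\Tr\Gamma\le0$. Let $a(t)=\delta/\sqrt{1-t}$, so that $\int_0^1a=2\delta$. We compute $\partial_tf$ by Proposition \ref{ito}. We bound $\im D_1$ by Proposition \ref{estimates}(ii), and the integral of $D_2$ by Proposition \ref{estimates}(iii) and Lemma \ref{holo}. This gives
\[
|\partial_tf|\le a(t)\Big(-m\,\partial_xf+\frac{7m^3}{\pi\ell}\Big).
\]
Integrate along the curves $t\mapsto x\pm m\int_0^ta$. Since $14m^3\delta/(\pi\ell)<1/8$, we obtain
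\[
f(1,x+2m\delta)\le f(0,x)+\tfrac18,\qquad f(1,x-2m\delta)\ge f(0,x)-\tfrac18.
\]
As $\eta\downarrow0$, $f(0,\cdot)$ tends to $\varphi*N_\nu$ and $f(1,\cdot)$ tends to $\varphi*\E N_H$. Any non-increasing function $N$ satisfies $N(x+\ell)\le\varphi*N(x)\le N(x-\ell)$. Since $2\ell+2m\delta\le\Delta$, the claim follows.
\end{proof}

Each $\Xi_j$ is $\sqrt{(1+|\epsilon_j|)/n}$ times a standard Gaussian vector of a real space of matrices. Moreover, $\|K\|_2^2\le m\sigma^2\sum_j\|\Xi_j\|_2^2$. So $H$ is a $\Delta$-Lipschitz function of a standard Gaussian vector, for the norm $\|\cdot\|_2$. Replacing $n$ by $2^ln$ and $Y$ by $Y\otimes I_{2^l}$ leaves $\nu$ unchanged and multiplies $\Delta$ by $2^{-l/2}$. Theorem \ref{gauss}(a) now follows from Lemma \ref{eig}.\hfill$\square$

\section{Proof of Theorem \ref{gauss}(b)}\label{sec:b}

\begin{propo}\label{point}
There is a constant $C$, depending only on $m$, such that for all $x\in\R$ and $M\ge C\log n$,
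\[
\Pro\{|N_H(x)-N_\nu(x)|>4mM\}\le C\exp\big(-M^2/(C\log n)\big).
\]
\end{propo}

Theorem \ref{gauss}(b) follows from this and Lemma \ref{union}, on taking $M=C'(\log n+u\sqrt{\log n})$ with $C'$ large.

\begin{proof}
Both counts lie in $[0,mn]$, so we may assume that $12\le M<n$. Fix $z$ with $\eta=\im z>0$. We will show that
\begin{equation}\label{goal}
|\im L_1(z)-\im L_0(z)|\le10mM
\end{equation}
outside an event of the stated probability, with $C$ independent of $z$. This is enough. Indeed, for $z=x+\sqrt\eta+i\eta$ and $\eta\downarrow0$, we have $\im L_1(z)\to\pi N_H(x)$ and $\im L_0(z)\to\pi N_\nu(x)$, and Fatou's lemma applies. We write $g_t(Z)$ and $\Gamma_t(Z)$ for the values of $g$ and $\Gamma$ at time $t$.

\emph{First step: choice of the spectral parameter.} Let $y=\re z-h$. If $0\le\Lambda\le R$ in $M_m$ and $J=\eta+\Lambda$, then
\[
-\im(y+iJ)^{-1}=(J+yJ^{-1}y)^{-1}\ge(\eta+R+\|y\|^2/\eta)^{-1}.
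\]
The same lower bound holds for $\Gamma_0(z+i\Lambda)$. Since $M<n$, the continuous map $\Lambda\mapsto\frac Mn\Gamma_0(z+i\Lambda)^{-1}$ sends $\{0\le\Lambda\le R\}$ into itself for large $R$. By Brouwer's theorem, there is a deterministic $\Lambda>0$ such that
\[
n\Gamma_0(Z_*)=M\Lambda^{-1},\qquad Z_*:=z+i\Lambda.
\]
Let $J_*=\im Z_*\ge\Lambda$. Then $J_*^{-1}\le\frac nM\Gamma_0(Z_*)$. At time $0$ we have $s=1$, so $\Gamma\le W^{-1}$ and \eqref{chi} give $\Tr(\Gamma_0\cS(\Gamma_0))\le m$. Therefore
\begin{equation}\label{cut}
\Tr\big(J_*^{-1}\cS(J_*^{-1})\big)\le m(n/M)^2.
\end{equation}

\emph{Second step: bounds up to a stopping time.} Put $\Theta_t=nJ_*^{1/2}g_t(Z_*)J_*^{1/2}$. Let $t_*$ be the first time at which $\|\Theta_t-\Theta_0\|=M/2$, with $t_*=1$ if there is none. As $-\im\Theta_0\ge M$, we have $n\Gamma_t(Z_*)\ge\frac M2J_*^{-1}$ for $t\le t_*$.

Let $E\in M_m$ be a matrix unit and let $Z(\zeta)=Z_*+\zeta J_*^{1/2}EJ_*^{1/2}$. Then $\im Z(\zeta)\ge(1-|\zeta|)J_*$. So $\zeta\mapsto\Gamma_t(Z(\zeta))$ is positive and harmonic on the unit disc. For $|\zeta|\le1/2$ and $t\le t_*$, Harnack's inequality gives
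\[
n\Gamma_t(Z(\zeta))\ge\tfrac M6J_*^{-1}\ge(\im Z(\zeta))^{-1}.
\]
Thus Proposition \ref{estimates}(iv) applies at $Z(\zeta)$. At the same points, \eqref{chi} and \eqref{cut} give
\[
\chi\le\bar\chi(t):=m\min\{(1-t)^{-1},n^2\},\qquad\text{and}\qquad\int_0^1\bar\chi=m(1+2\log n).
\]
Each entry of $\Theta_t$ has the form
\[
\partial_\zeta L_t(Z(\zeta))\big|_{\zeta=0}=\frac1\pi\int_0^{2\pi}e^{-i\phi}L_t\big(Z(e^{i\phi}/2)\big)\,\ud\phi.
\]
Consider the $m^2+1$ complex processes given by $L_t(Z_*)$ and the entries of $\Theta_t$. By Propositions \ref{ito} and \ref{estimates}, up to time $t_*$ each has drift at most $3m^4\bar\chi(t)$ in modulus, and quadratic variation of rate at most $8m\bar\chi(t)$.

\emph{Third step: the stopping time is not reached.} If $C$ is large, each integrated drift is at most $M/(8m)$. A real continuous martingale that starts at $0$ and has quadratic variation at most $V$ leaves $[-c,c]$ with probability at most $2e^{-c^2/2V}$. Hence, outside an event of probability $C\exp(-M^2/(C\log n))$, all the processes stay within $M/(4m)$ of their initial values up to time $t_*$. Then $\|\Theta_{t_*}-\Theta_0\|\le M/4$, which forces $t_*=1$. In particular,
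\begin{equation}\label{good}
|L_1(Z_*)-L_0(Z_*)|\le M,\qquad\|\Theta_1-\Theta_0\|\le M/2.
\end{equation}

\emph{Fourth step: return to $z$.} For $t\in\{0,1\}$ and $\im\zeta\ge0$, let $\psi_t(\zeta)=L_t(z+\zeta\Lambda)$. The derivative $\psi_t'(\zeta)=n\Tr(\Lambda g_t(z+\zeta\Lambda))$ has negative imaginary part, and $\zeta\psi_t'(\zeta)\to mn$ as $\zeta\to i\infty$. So $\psi'_t(\zeta)=\int(\zeta-y)^{-1}\ud\varrho_t(y)$ for a finite positive measure $\varrho_t$. Integrating along the segment $[0,i]$, we find
\[
\im\psi_t(0)-\im\psi_t(i)+\re\psi_t'(i)=\int_{y\ne0}\Big(\arctan\frac1y-\frac y{1+y^2}\Big)\ud\varrho_t(y).
\]
The integrand has modulus $\int_{|y|}^\infty2(1+u^2)^{-2}\ud u\le\pi/(1+y^2)$. Hence the right side has modulus at most $\pi|\im\psi_t'(i)|$.

By the choice of $\Lambda$, $|\im\psi_0'(i)|=mM$. By \eqref{good} and $\Lambda\le J_*$, we have $|\psi_1'(i)-\psi_0'(i)|\le mM/2$. Therefore
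\[
|\im\psi_1(0)-\im\psi_0(0)|\le M+\tfrac12mM+\tfrac52\pi mM\le10mM,
\]
which is \eqref{goal}.
\end{proof}

\section{Proofs of Theorems \ref{haar}, \ref{location}, \ref{rigidity} and \ref{mult}}\label{sec:haar}

\subsection{First step: Cayley transforms}
For each $j$, take two new independent Gaussian matrices $\Xi_j,\Xi_j'$ as in \eqref{cov}. We use $\epsilon=0$ in the unitary case and $\epsilon=-1$ in the orthogonal case. Put
\[
V_j=2(1+i\sqrt2\,\Xi_j)^{-1}-1,\qquad V_j'=2(1+i\sqrt2\,\Xi_j')^{-1}-1.
\]
These matrices are unitary, and they are real when $\epsilon=-1$. So $(V_jU_jV_j')_j$ has the same law as $(U_j)_j$. We condition on the $U_j$. It suffices to prove Theorem \ref{haar} for $H=A+Q((V_jU_jV_j')_j,B)$, where the $U_j$ are now fixed unitary matrices.

Define $\mathsf v_j,\mathsf v_j'$ by the same formulas, with semicircular variables $\xi_j,\xi_j'$ in place of $\Xi_j,\Xi_j'$. A standard semicircular $\xi$ satisfies $\tau((1+c\xi^2)^{-1})=(\sqrt{1+4c}-1)/(2c)$, which equals $1/2$ for $c=2$. By the symmetry of its law, $\tau(\mathsf v_j)=\tau(\mathsf v_j')=0$.

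\begin{lem}
The elements $w_j=\mathsf v_jU_j\mathsf v_j'$ are free Haar unitaries, free from $M_n$.
\end{lem}

\begin{proof}
Consider a product $F_0w_{j_1}^{\pm1}F_1\cdots w_{j_l}^{\pm1}F_l$ with $l\ge1$ and $F_i\in M_n$. Suppose that each inner $F_i$ either has trace zero, or equals $1$ and separates two letters that are not mutually inverse. We must show that the product has trace zero. Substitute the definition of the $w_j$. Split $F_0$, $F_l$ and each $U_j^{\pm1}$ into a scalar and a matrix of trace zero. Each resulting term is a multiple of a non-empty product of centered elements. In it, neighbours come from different members of the free family formed by $M_n$, the $\xi_j$ and the $\xi_j'$. So each term has trace zero.
\end{proof}

We may therefore realize $h$ by replacing the Gaussian matrices in $H$ with semicircular variables. Its law $\nu$ does not depend on the $U_j$.

\subsection{Second step: linearization}
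Expand the Cayley transforms in $Q=\frac12(Q+Q^*)$. This writes $H$ as a deterministic Hermitian matrix $A'$ plus a sum of words $F_0R_1^{-1}F_1\cdots R_l^{-1}F_l$ and their adjoints. Here the $F_i$ are deterministic, and each $R_i$ is one of the matrices $1\pm i\sqrt2\,\Xi_j$, $1\pm i\sqrt2\,\Xi_j'$. In particular $\|R_i^{-1}\|\le1$.

The product $R_1^{-1}F_1\cdots R_l^{-1}$ is the upper right block of the inverse of the bidiagonal matrix with diagonal $R_1,\dots,R_l$ and superdiagonal $-F_1,\dots,-F_{l-1}$. Let $S$ be the direct sum of these bidiagonal matrices. The sum of the words is then $E_1^*S^{-1}E_2$, with deterministic block columns $E_1,E_2$. Set
\[
E=\begin{pmatrix}E_2\\E_1\end{pmatrix},\qquad D=-\begin{pmatrix}0&S\\S^*&0\end{pmatrix},\qquad\cL(x)=\begin{pmatrix}A'-x&E^*\\E&D\end{pmatrix}.
\]
Then $H-x=A'-x-E^*D^{-1}E$ is the Schur complement of $D$ in $\cL(x)$. The matrix $\cL(x)$ is a Gaussian pencil as in Theorem \ref{gauss}, whose size $m$ and coefficients $C_j$ depend only on $Q$. Let $\nu_x$ be the law of its free version.

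The block $D$ is invertible and unitarily equivalent to $-D$. So it has $n_0=(m-1)n/2$ positive eigenvalues. All of this remains true in the free model. By Lemma \ref{inertia},
\begin{equation}\label{exact}
N_{\cL(x)}(0)=n_0+N_H(x),\qquad N_{\nu_x}(0)=n_0+N_\nu(x).
\end{equation}

\subsection{Third step: proof of Theorem \ref{haar}}
By \eqref{exact}, Proposition \ref{point} holds for $N_H(x)-N_\nu(x)$. Part (b) follows from Lemma \ref{union}.

For part (a), assume that $\|B_i\|\le1$. Then $\sigma$, $\|E\|$ and $\|D^{-1}\|$ are bounded by a constant $\kappa\ge1$ depending only on $Q$, in both models. For real $y$ with $|y|\le1/(2\kappa)$, the block $D-y$ has the same inertia as $D$, and $\|(D-y)^{-1}-D^{-1}\|\le2\kappa^2|y|$. Hence the Schur complement in the free version of $\cL(x)-y$ is within $3\kappa^4|y|$ of $h-x$. By Lemma \ref{inertia},
\[
N_\nu(x+3\kappa^4|y|)\le N_{\nu_x}(y)-n_0\le N_\nu(x-3\kappa^4|y|).
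\]
Suppose that $82m^3\kappa/\sqrt n\le1/(2\kappa)$. Apply Proposition \ref{count} to $\cL(x)$ at the point $0$, and use \eqref{exact} and the last display. This proves \eqref{sandwich} for $H$ and $\nu$, with $\Delta=C_Q/\sqrt n$.

The Cayley transform is Lipschitz for $\|\cdot\|_2$. So, after increasing $C_Q$, the matrix $H$ is a $\Delta$-Lipschitz function of a standard Gaussian vector. Tensoring $A$, the $B_i$ and the $U_j$ with $I_{2^l}$ does not change $\nu$. Lemma \ref{eig} now gives (a).

Only boundedly many values of $n$ remain. For these, let $c_Q$ bound the norm of $Q$ on contractions. By Lemma \ref{inertia}, both $\la_k(H)$ and $\gamma(\alpha)$, for $k-1<\alpha<k$, are within $c_Q$ of $\la_k(A)$. So (a) holds after increasing $C_Q$ again.\hfill$\square$

\subsection{The additive and multiplicative models}
By independence and invariance, we may replace $P_n$ by $UP_nU^*$, with $U$ an independent Haar matrix. This does not change the joint law of the spectra of $X_n$, $P_n$ and $\wtX$. We then condition on $X_n$ and $P_n$, and discard the trivial case where one of them vanishes.

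In the additive model the two matrices play symmetric roles, so we may assume that $\|P_n\|\le\|X_n\|$. Apply Theorem \ref{haar} with $A=X_n/\|P_n\|$, $B_1=P_n/\|P_n\|$ and $Q=U(\re B_1)U^*$. This gives Theorems \ref{location} and \ref{rigidity}.

For Theorem \ref{mult}, keep the same $B_1$ and take $A=X_n/(\|X_n\|\|P_n\|)$, $B_2=(X_n/\|X_n\|)^{1/2}$ and $Q=B_2^*U(\re B_1)U^*B_2$.\hfill$\square$

\section{Proof of Corollary \ref{bbp}}\label{sec:cor}
By Theorem \ref{location} and the Borel--Cantelli lemma, $\max_i|\la_i(\wtX)-\gamma(i-\frac12)|\to0$ almost surely. We now estimate these quantiles.

Let $\mathsf x,\mathsf p$ be free with laws $\mu_{X_n},\mu_{P_n}$. Let $e$ be the support projection of $\mathsf p$, so that $\tau(e)\to0$. If $y=y^*$ is centered and free from $e$, and $\tau(e)\le1/k$ for an integer $k$, then
\begin{equation}\label{compress}
\|eye\|\le3\|y\|/\sqrt k.
\end{equation}
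Indeed, we may enlarge $e$ so that $\tau(e)=1/k$. In $e\mathcal Ae$, the element $k\,eye$ then has the law of a sum of $k$ free copies of $y$ \cite[Lecture 14]{NS}. Such a sum has norm at most $(1+2\sqrt k)\|y\|$ \cite{Voi}.

Fix $\eps>0$. For $x\ge b+2\eps$ and large $n$, write
\[
R=(x-\mathsf x)^{-1}=\frac1{x-b}+\frac{f_x(\mathsf x)}{(x-b)^2},\qquad f_x(y)=\frac{(y-b)(x-b)}{x-y}.
\]
The functions $f_x$ are bounded and Lipschitz on $[a-1,b+\eps]$, uniformly in $x$. By \eqref{compress} and the convergence of $\mu_{X_n}$, we have $\|eRe-G_{\mu_X}(x)e\|=o(1)(x-b)^{-2}$, uniformly in $x$. On the other hand, $|G_{\mu_X}(x\pm\eps)-G_{\mu_X}(x)|\ge c_\eps(x-b)^{-2}$ for some $c_\eps>0$. So for large $n$,
\[
G_{\mu_X}(x+\eps)\,e\le eRe\le G_{\mu_X}(x-\eps)\,e\qquad\text{for all }x\ge b+2\eps.
\]
The operator $\mathsf x+\mathsf p-x$ is congruent to $R^{1/2}\mathsf pR^{1/2}-1$. By the polar decomposition of $eR^{1/2}$, the operator $R^{1/2}\mathsf pR^{1/2}$ has the same distribution away from zero as $(eRe)^{1/2}\mathsf p(eRe)^{1/2}$. Hence, by Lemma \ref{inertia}, $N_{\nu_n}(x)$ is $n$ times the trace of the positive spectral projection of $\mathsf p-(eRe)^{-1}$ in $e\mathcal Ae$. For $y>b$, the inequality $\theta_i>1/G_{\mu_X}(y)$ is equivalent to $\rho_i>y$. Therefore
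\[
\#\{i:\rho_i>x+\eps\}\le N_{\nu_n}(x)\le\#\{i:\rho_i>x-\eps\}\qquad(x\ge b+2\eps).
\]
It follows that $\gamma(i-\frac12)\le\rho_i+2\eps$ for all $i$, and that $\gamma(i-\frac12)\ge\rho_i-2\eps$ when $\rho_i\ge b+4\eps$.

For the remaining $i\le k_n$, let $r_n$ be the rank of $P_n$. Interlacing gives $\la_i(\wtX)\ge\la_{k_n+r_n}(X_n)$. This tends to $b$, because $k_n+r_n=o(n)$ and $b$ is in the support of $\mu_X$. As $\eps$ is arbitrary, the proof is complete.\hfill$\square$

\section{Appendix: counting functions}

\subsection{Inertia and smoothing}

\begin{lem}\label{inertia}
In a finite von Neumann algebra with a faithful trace, let $\iota(y)$ be the trace of $1_{(0,\infty)}(y)$, for $y=y^*$. Then $\iota$ is non-decreasing, and $\iota(c^*yc)=\iota(y)$ for invertible $c$. In particular, for invertible $D$,
\[
\iota\begin{pmatrix}A&E^*\\E&D\end{pmatrix}=\iota(D)+\iota(A-E^*D^{-1}E).
\]
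\end{lem}

\begin{proof}
Let $e$ be a projection such that the quadratic form of $y$ is strictly positive on the non-zero vectors of its range. Then $e\wedge1_{(-\infty,0]}(y)=0$, so $e$ has trace at most $\iota(y)$. Thus $\iota(y)$ is the largest trace of such a projection. This gives the first two claims, since an invertible element maps the range of a projection onto the range of an equivalent one. The last claim follows by block Gaussian elimination.
\end{proof}

\begin{lem}\label{holo}
Let $F$ be holomorphic on the upper half-plane with $|F(z)|\le1/\im z$. Let $\varphi(x)=\ell^{-1}(1-|x|/\ell)_+$. Then $|\int\varphi(x)F(x+i\eta)\,\ud x|\le7/\ell$ for all $\eta>0$.
\end{lem}

\begin{proof}
Call the integral $I(\eta)$. We have $\|\varphi\|_{L^1}=1$ and $\|\varphi'\|_{L^1}=2/\ell$, and the measure $\varphi''$ has total variation $4/\ell^2$. The Cauchy--Riemann equations and integration by parts give $|I|\le1/\eta$, $|I'|\le2/(\ell\eta)$ and $|I''|\le4/(\ell^2\eta)$. Insert these bounds in Taylor's formula
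\[
I(\eta)=I(\eta+\ell)-\ell I'(\eta+\ell)+\int_0^\ell yI''(\eta+y)\,\ud y.\qedhere
\]
\end{proof}

\subsection{From counting functions to eigenvalues}

\begin{lem}\label{eig}
Let $\nu$ be a compactly supported probability measure and let $\Delta>0$. For each $l\ge0$, let $H_l$ be a random Hermitian matrix of size $2^ld$. Suppose that $H_l$ is a $2^{-l/2}\Delta$-Lipschitz function of a standard Gaussian vector, for $\|\cdot\|_2$. Suppose also that $H_l$ and $\nu$ satisfy \eqref{sandwich} with $2^{-l/2}\Delta$ in place of $\Delta$. Then
\[
\Pro\{\Delta_k(H_0,\nu)>(24+2u)\Delta\}\le2e^{-u^2}\qquad(1\le k\le d,\ u\ge0).
\]
\end{lem}

\begin{proof}
Write $\la_j=\la_j(H_0)$. By the Hoffman--Wielandt inequality, an average of $i$ of the $\la_j$ is $\Delta/\sqrt i$-Lipschitz. By Gaussian concentration, it deviates from its mean by $3\Delta$ in a given direction with probability at most $e^{-9i/2}$. Note that $\sum_{i\ge1}e^{-9i/2}<1/8$. We claim that
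\begin{equation}\label{mid}
|\E\la_k-\gamma(\alpha)|\le4\Delta\qquad\text{for }k-\tfrac34\le\alpha\le k-\tfrac14.
\end{equation}

Suppose that $\E\la_k>\gamma(\alpha)+4\Delta$, and put $x=\gamma(\alpha)+\Delta$. By \eqref{sandwich}, $\E N_{H_0}(x)\le k-\frac18$. If $\la_{k-i+1}\le x$, then the average of $\la_{k-i+1},\dots,\la_k$ is at most $x$, while its mean exceeds $x+3\Delta$. Summing over $i$ gives $\E N_{H_0}(x)>k-\frac18$, a contradiction.

Suppose next that $\E\la_k<\gamma(\alpha)-4\Delta$, and choose $x$ with $\E\la_k+3\Delta<x<\gamma(\alpha)-\Delta$. By \eqref{sandwich}, $\E N_{H_0}(x)\ge k-\frac78$. The same argument with the averages of $\la_k,\dots,\la_{k+i-1}$ gives $\E N_{H_0}(x)<k-\frac78$. This proves \eqref{mid}.

Now apply \eqref{mid} to $H_l$, with the indices $2^l(k-1)+1$ and $2^lk$. We find that $\gamma$ varies by at most $8\cdot2^{-l/2}\Delta$ on each of the intervals
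\[
k-1+2^{-l}[\tfrac14,\tfrac34],\qquad k-2^{-l}[\tfrac14,\tfrac34].
\]
Consecutive intervals overlap, and together they cover $(k-1,k)$. Hence, for all $\alpha\in(k-1,k)$,
\[
|\E\la_k-\gamma(\alpha)|\le\Big(4+8\sum_{l\ge1}2^{-l/2}\Big)\Delta\le24\Delta.
\]
Gaussian concentration of $\la_k$ finishes the proof.
\end{proof}

\begin{lem}\label{union}
Let $H$ be a random Hermitian $d\times d$ matrix. If $\Pro\{|N_H(x)-N_\nu(x)|>M\}\le p$ for every $x$, then $\Pro\{\cK(H,\nu)>M+1\}\le2dp$.
\end{lem}

\begin{proof}
By Fatou's lemma, the hypothesis also holds for the left limits at $x$. Apply both versions at $\gamma(1),\dots,\gamma(d-1)$. For $\gamma(j+1)\le x<\gamma(j)$ we have $j\le N_\nu(x)\le j+1$. Outside the exceptional events, monotonicity gives $j-M\le N_H(x)\le j+1+M$ for the same $x$.
\end{proof}

\end{document}
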